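\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\p{\partial}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Poisson pair and triple correlation of phase shifts: spherical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S_h$ be the scattering matrix, at a fixed energy, of $h^2\Delta+V$ on $\RR^d$, where $V$ is a smooth, compactly supported, nontrapping central potential. Doron and Smilansky predicted that the eigenvalues of such a matrix are correlated, at the scale of their mean spacing, like independent random points.

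We prove this at the level of pairs and triples for \emph{every} such potential, on any compact range of positive angular momenta where the scattering angle has no critical point. The pair correlation of the individual matrix $S_h$ converges to the Poisson one outside a set of $1/h$ of density zero, and the triple correlation is Poisson on average over $1/h$. Both statements come with a power saving, and both hold for scattering by a ball.

The proof rests on an asymptotic formula for rational points near a hypersurface which is not a quadric, at distances so small that the formula fails for quadrics.
\end{abstract}

\maketitle

\section{Introduction}

We study the fine distribution of the eigenvalues of the scattering matrix for
\[
H=h^2\Delta+V-E \quad\text{on } \RR^d,\qquad d\ge2 .
\]
Here $\Delta$ is the positive Laplacian, $V\in C_c^\infty(\RR^d)$ is real and depends only on $r=|x|$, and $E>0$ is fixed. After division by $E$ we may take $E=1$. We write $k=1/h$.

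Let $Y$ be a spherical harmonic of degree $l$, and put $\nu=l+(d-2)/2$. Up to a constant, there is one smooth solution of $Hu=0$ of the form $r^{-(d-2)/2}f(r)Y$. For large $r$ the function $f$ is a multiple of
\begin{equation}\label{eq:beta}
H^{(2)}_\nu(kr)+e^{i\beta_{l,h}}H^{(1)}_\nu(kr).
\end{equation}
The number $e^{i\beta_{l,h}}$ is the eigenvalue of the scattering matrix $S_h$ on $Y$, and $\beta_{l,h}/2$ is the phase shift. Datchev, Gell-Redman, Hassell and Humphries \cite{DGHH} showed, under two dynamical conditions, that the eigenvalues belonging to rays which meet the potential equidistribute on the circle. Our subject is what happens at the scale of the mean spacing, which is of order $h$. The multiplicities are forced by the symmetry, so we count each $l$ once.

We impose two conditions of the same kind. Put $P(r)=r^2(1-V(r))$. The first is
\begin{equation}\label{eq:nt}
P'(r)>0 \quad\text{whenever } P(r)>0 .
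\end{equation}
It holds if no trajectory of energy $1$ is trapped, since otherwise $P$ has a positive critical value, which gives a circular orbit. Under \eqref{eq:nt}, a trajectory with angular momentum $\alpha>0$ has a single turning point $r_\alpha$, where $P(r_\alpha)=\alpha^2$. It is deflected through the \emph{scattering angle}
\[
\Sigma(\alpha)=\pi-2\int_{r_\alpha}^\infty\frac{\alpha\,dr}{r\sqrt{P(r)-\alpha^2}} .
\]
The second condition concerns a compact interval $J\subset(0,\infty)$ of positive length:
\begin{equation}\label{eq:twist}
\Sigma'(\alpha)\ne0\quad\text{for }\alpha\in J .
\end{equation}

Consider the points $x_l=\beta_{l,h}/2\pi\in\RR/\ZZ$ with $\nu/k\in J$. Their number is $N=|J|k+O(1)$. For bounded intervals $I,I'\subset\RR$, their pair and triple correlations are
\begin{align*}
R_2(k;I)&=\frac1N\#\big\{(l_1,l_2)\text{ distinct}:\ x_{l_2}-x_{l_1}\in N^{-1}I+\ZZ\big\},\\
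R_3(k;I,I')&=\frac1N\#\big\{(l_1,l_2,l_3)\text{ distinct}:\ x_{l_2}-x_{l_1}\in N^{-1}I+\ZZ,\ \ x_{l_3}-x_{l_1}\in N^{-1}I'+\ZZ\big\}.
\end{align*}
For independent uniformly distributed points these tend to the Poisson values $|I|$ and $|I||I'|$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, if $V$ satisfies \eqref{eq:nt} and $J$ satisfies \eqref{eq:twist}, then for all bounded intervals $I,I'$, as $K\to\infty$,
\begin{gather}
\frac1K\int_K^{2K}\big|R_2(k;I)-|I|\big|\,dk=O(K^{-c}),\label{eq:pair}\\
\frac1K\int_K^{2K}R_3(k;I,I')\,dk=|I||I'|+O(K^{-c}).\label{eq:triple}
\end{gather}
\end{theorem}

The absolute value in \eqref{eq:pair} is inside the integral, so this is a statement about individual matrices. To describe the gaps, let $\mathcal G(k;s)$ be the proportion of the indices $l$ for which $x_{l'}-x_l\in[0,s/N]+\ZZ$ for some $l'\ne l$.

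\begin{corollary}\label{cor:main}
Under the same hypotheses, there is a set $\mathcal K\subset(0,\infty)$ of density one such that $R_2(k;I)\to|I|$ for every bounded interval $I$, as $k\to\infty$ in $\mathcal K$. Moreover, for every $s>0$,
\[
\limsup_{K\to\infty}\frac1K\int_K^{2K}|\mathcal G(k;s)-s|\,dk\le \frac{s^2}2 .
\]
\end{corollary}

Thus there is no level repulsion, and the spacing distribution agrees with $1-e^{-s}$ to first order at $s=0$.

\begin{remark}
No genericity or Diophantine condition is placed on $V$. Every nonzero potential satisfying \eqref{eq:nt} has intervals satisfying \eqref{eq:twist}; see Section~\ref{sec:examples}.
\end{remark}

\begin{remark}
We do not obtain correlations of order four or more, the full spacing distribution, or the triple correlation at individual $k$. The exceptional set of $k$ cannot be removed from Proposition~\ref{prop:corr}, the general statement behind Theorem~\ref{thm:main}. That proposition covers the points $l^2/k$, which all lie in $k^{-1}\ZZ$ when $k$ is an integer.
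\end{remark}

The same holds for the Dirichlet problem outside the ball of radius $R$. At frequency $k$ the eigenvalues are $e^{2\pi ix_l}=-H^{(2)}_\nu(kR)/H^{(1)}_\nu(kR)$, and we form $R_2$, $R_3$ and $\mathcal G$ from these points. (The conjugate convention makes no difference.)

\begin{theorem}\label{thm:ball}
For the ball, the conclusions of Theorem~\ref{thm:main} and Corollary~\ref{cor:main} hold for every compact interval $J\subset(0,R)$. If $R_2$ is formed instead from all the $N=\lfloor Rk\rfloor+1$ points with $0\le l\le Rk$, then the left side of \eqref{eq:pair} still tends to zero.
\end{theorem}

A coincidence of two phase shifts is an equation for $k$. Both the mean of $R_3$ and the mean square of $R_2$ involve two such equations. Eliminating $k$ leaves the problem of counting integer points of size $K$ within distance $1/K$ of a cone in $\RR^5$ or $\RR^6$. Curvature alone does not determine the answer at this distance, because a rational quadratic form takes no small nonzero values. We show that a condition on the third derivatives is enough, and that the cones coming from phase shifts always satisfy it. In its simplest form the counting result is as follows.

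\begin{theorem}\label{thm:rational}
Let $r\ge3$, and let $f$ be smooth near a closed cube $\Omega\subset\RR^r$. Suppose that at every point of $\Omega$ the quadratic form $f''$ is nondegenerate and does not divide the cubic form $f'''$. There is $c=c(r)>0$ such that, as $K\to\infty$, uniformly for $K^{-1-c}\le\delta\le K^{-1+c}$,
\[
\#\big\{(q,u)\in\ZZ\times\ZZ^r:\ K\le q\le2K,\ u/q\in\Omega,\ \dist(qf(u/q),\ZZ)\le\delta\big\}\sim2\delta|\Omega|\int_K^{2K}q^r\,dq .
\]
\end{theorem}

Huang \cite{Hu} proved asymptotics of this kind for $\delta\ge K^{-1+\epsilon}$, assuming only that $f''$ is nondegenerate. The example $f(s)=|s|^2$ shows that his exponent is the best possible under that assumption.

The equidistribution theorem of \cite{DGHH} has been extended, under hypotheses on periodic points, to noncentral potentials \cite{GHZ}, to trapping situations \cite{In} and to convex obstacles \cite{GI}. These results concern arcs of fixed length. The prediction of Poisson pair correlation for integrable scattering is due to Doron and Smilansky \cite{DS}, and is the counterpart of the conjecture of Berry and Tabor \cite{BT} for closed systems. The closest earlier theorem is that of Zelditch and Zworski \cite{ZZ}. They proved it for almost every member of a two-parameter family of surfaces of revolution, along sparse sequences of energies; see also \cite{Ze} for quantum maps. Their argument averages over the family, and does not identify any scatterer for which the conclusion holds.

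For closed systems, Poisson pair correlation was proved for almost all flat tori by Sarnak \cite{Sa}. It has been proved under Diophantine conditions for several models whose levels are values of quadratic polynomials \cite{EMM2,Ma,KMW,Lu}. Triple correlation is known for almost all tori of large dimension \cite{Va}, and on average over two-dimensional tori \cite{ABR}. Kim, Marklof and Welsh \cite{KMW} describe how little is known about it for specified systems. For arithmetic sequences with Poisson correlations of higher order, see \cite{LT,LRT}.

Our proof of the counting theorem draws on several known ideas. We attach a lattice to each point of the hypersurface, as in \cite{EM,BY}, and control these lattices by the integral inequalities of Eskin, Margulis and Mozes \cite{EMM1}. On a small piece of the cone we count with the osculating quadric, by the theta function method of G\"otze \cite{Go} and of Buterus, G\"otze, Hille and Margulis \cite{BGHM}. A quantitative form of the linearization argument of Dani and Margulis \cite{DM} then shows that the cubic term keeps most osculating quadrics away from rational ones.

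\medskip
\noindent\textbf{Notation:} We write $a\lesssim b$ for $a=O(b)$, and $e(t)=e^{2\pi it}$. The positive constants $c$ and $C$ may change from line to line. When they occur as exponents they depend only on the dimension of the counting problem. In Sections \ref{sec:dyn}--\ref{sec:corr}, $r$ is an integer.

\section{Asymptotics for the eigenvalues of $S_h$}

The approximation in \cite{DGHH} has error $O(h)$, which is as large as the mean spacing. We need one more term.

\begin{lemma}\label{lem:wkb}
Assume \eqref{eq:nt}, and let $J'\subset(0,\infty)$ be a compact interval. There are real functions $G,G_1\in C^\infty(J')$, with $2\pi G'=\Sigma$, such that uniformly for $\nu/k\in J'$,
\begin{equation}\label{eq:wkb}
x_l=kG(\nu/k)+k^{-1}G_1(\nu/k)+O(k^{-2})\pmod 1 .
\end{equation}
\end{lemma}

\begin{proof}
With $r=e^t$ and $\alpha=h\nu$, the radial equation is $h^2f_{tt}=(\alpha^2-P(e^t))f$. It has one turning point, which is simple. Fix $r_+>\max J'$ beyond the support of $V$. Fix also an interval $[t_-,t_+]$ whose interior contains $\log r_+$ and the turning points for all $\alpha\in J'$. Let $\zeta(t,\alpha)$ be the smooth solution of $\zeta\zeta_t^2=\alpha^2-P(e^t)$ vanishing at the turning point. By \cite[Chapter 11, Theorem 7.1]{Ol}, there is a solution
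\[
f_A=|\zeta_t|^{-1/2}\Big((1+h^2A_1)\Ai(h^{-2/3}\zeta)+h^{4/3}B_0\Ai'(h^{-2/3}\zeta)+\text{error}\Big)
\]
on $[t_-,t_+]$, and a solution $f_B$ with $\Bi$ in place of $\Ai$. The coefficients $A_1,B_0$ are real and smooth in $(t,\alpha)$. The errors and their first derivatives are uniformly $O(h^3)$ relative to the envelopes of the Airy functions and their derivatives.

The regular solution $f\sim e^{\nu t}$ is positive and increasing to the left of the turning point, by convexity. At $t_-$, the numbers $f_B$ and $-h\p_tf_B$ are positive and exponentially large, while $f_A$ and $h\p_tf_A$ are exponentially small. Taking Wronskians at $t_-$ shows that $f$ is a multiple of $f_A+O(e^{-c/h})f_B$. By the expansions of the Airy functions, near $r_+$ the function $(r^2-\alpha^2)^{1/4}f$ is therefore a multiple of
\[
\cos\Big(k\int_{r_\alpha}^r\sqrt{P(s)-\alpha^2}\,\frac{ds}s-\frac\pi4+h\phi(r,\alpha)\Big)+O(h^2),
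\]
with $\phi$ smooth. Debye's expansion \cite[9.3.15--16]{AS} gives, with $\phi_0$ real and smooth for $r>\alpha>0$,
\begin{equation}\label{eq:debye}
(r^2-\alpha^2)^{1/4}H_\nu^{(1)}(kr)=\sqrt{\frac{2h}\pi}\,(1+O(h^2))\exp i\Big(k\int_\alpha^r\sqrt{s^2-\alpha^2}\,\frac{ds}s-\frac\pi4+h\phi_0(r,\alpha)\Big).
\end{equation}
Compare with \eqref{eq:beta} on an interval of length $O(h)$ at $r_+$ containing a full oscillation. This gives \eqref{eq:wkb}, with $\pi G_1=(\phi-\phi_0)(r_+,\cdot)$ and
\begin{equation}\label{eq:G}
\pi G(\alpha)=\int_{r_\alpha}^{r_+}\sqrt{P(s)-\alpha^2}\,\frac{ds}s-\int_\alpha^{r_+}\sqrt{s^2-\alpha^2}\,\frac{ds}s .
\end{equation}
Differentiation gives $2\pi G'=\Sigma$.
\end{proof}

\section{Dynamics of lattices}\label{sec:dyn}

For a lattice $\Gamma\subset\RR^m$, let $\hgt_j(\Gamma)$ be the maximum of $1/\covol L$ over the subgroups $L\subset\Gamma$ of rank $j$. Put $\hgt_0=1$ and $\hgt=\max_{0\le j\le m}\hgt_j$. Minkowski's second theorem gives
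\begin{equation}\label{eq:mink}
\#\{v\in\Gamma:|v|\le Y\}\asymp\max_jY^j\hgt_j(\Gamma).
\end{equation}
In particular, any ball of radius $Y\ge1$ contains $O(Y^m\hgt\Gamma)$ points of any translate of $\Gamma$. If $\covol\Gamma=1$, then $\Gamma$ has a basis of vectors of length $O(\hgt\Gamma)$, and the dual lattice satisfies $\hgt\Gamma^*=\hgt\Gamma$.

The next lemma is the argument of \cite[Section 5]{EMM1}, arranged so that no group action is needed.

\begin{lemma}\label{lem:iter}
Let $p>0$, let $U$ be a closed cube of side $1$, and let $g:U\times(0,1]\to SL_m(\RR)$ be continuous. Assume the following.
\begin{enumerate}
\item[(a)] $\|g(s',\rho')g(s,\rho)^{-1}\|\le C_0(\rho/\rho')^{C_0}$ whenever $\rho'\le\rho$ and $|s-s'|_\infty\le\rho$.
\item[(b)] There are an integer $M\ge2$ and $\kappa,\rho_0>0$ such that
\[
\frac1{|U'|}\int_{U'}\|g(s',\rho/M)v\|^{-p}\,ds'\le\kappa\|g(s,\rho)v\|^{-p}
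\]
for every subcube $U'$ with centre $s$ and side $\rho\le\rho_0$, and every nonzero decomposable $v\in\bigwedge^j\RR^m$ with $0<j<m$.
\end{enumerate}
There is $C_1=C_1(m,p,C_0)$ such that, if $\gamma\ne0$ and $M^\gamma\ge C_1\kappa$, then for all lattices $\Lambda$, all $s_0\in U$ and all $\rho\le1$,
\[
\int_U\hgt(g(s,\rho)\Lambda)^p\,ds\lesssim1+(\covol\Lambda)^{-p}+\rho^{-\gamma}\hgt(g(s_0,1)\Lambda)^p .
\]
The implied constant depends only on $m,p,C_0,M,\kappa,\rho_0,\gamma$.
\end{lemma}

\begin{proof}
Let $U'$ be as in (b), let $s'\in U'$, and put $\Gamma=g(s,\rho)\Lambda$ and $g'=g(s',\rho/M)g(s,\rho)^{-1}$. Let $L$ attain $\hgt_j(\Gamma)$, and let $g'L'$ attain $\hgt_j(g'\Gamma)$. By (a), $\covol L'\lesssim\covol L$. Both subgroups are primitive, so if $L'\ne L$ then $L\cap L'$ has rank $j-a$ for some $a\ge1$. The inequality
$\covol(L\cap L')\covol(L+L')\le\covol L\,\covol L'$
of \cite[Lemma 5.6]{EMM1} then gives $\hgt_j(\Gamma)^2\lesssim\hgt_{j-a}(\Gamma)\hgt_{j+a}(\Gamma)$. In either case,
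\[
\hgt_j(g'\Gamma)^p\le(\covol g'L)^{-p}+C\sum_{1\le a\le\min(j,m-j)}\big(\hgt_{j-a}(\Gamma)\hgt_{j+a}(\Gamma)\big)^{p/2}.
\]
Average over $s'$ using (b). By (a), each $\hgt_j(\Gamma)$ is comparable to $\hgt_j(g(s',\rho)\Lambda)$, with constants independent of $M$. Now sum over a partition of $U$ into cubes of side $\rho=M^{-i}\le\rho_0$, and use the Cauchy--Schwarz inequality. For $\phi_j(i)=\int_U\hgt_j(g(s,M^{-i})\Lambda)^pds$ we obtain
\[
\phi_j(i+1)\le\tfrac12C_1\kappa\,\phi_j(i)+C\sum_a\big(\phi_{j-a}(i)\phi_{j+a}(i)\big)^{1/2}.
\]
Put $\Phi(i)=\max_{0<j<m}\epsilon^{j(m-j)}\phi_j(i)$. The exponent $j(m-j)$ exceeds the mean of its values at $j\pm a$ by $a^2$. Hence, for $\epsilon$ small,
\[
\Phi(i+1)\le M^\gamma\Phi(i)+1+(\covol\Lambda)^{-p}.
\]
Iterate this, noting when $\gamma>0$ that $\hgt\ge\max(1,1/\covol)$. Hypothesis (a) takes care of the scales above $\rho_0$ and of those between powers of $M$.
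\end{proof}

From now on $r\ge3$ and $n=r+2$, and points of $\RR^n$ are written $x=(q,u,y)\in\RR\times\RR^r\times\RR$. Call a real function $f$ on $[-1,1]^r$ \emph{admissible} if its $C^{N_0}$ norm and $|\det f''|^{-1}$ are bounded by a fixed constant, on which implied constants may depend. The integer $N_0=N_0(n)$ is chosen in Section~\ref{sec:count}. Put $U=[-\frac12,\frac12]^r$, and define
\begin{gather*}
L_s(q,u,y)=\big(q,\ qs+u,\ qf(s)+f'(s)u+y\big),\qquad a_\rho(q,u,y)=(\rho q,u,y/\rho),\\
g(s,\rho)=a_\rho L_s^{-1},\qquad Q_s(q,u,y)=qy-\tfrac12f''(s)(u,u).
\end{gather*}
The map $g(s,\rho)$ has determinant one. It magnifies the part of the cone $y=qf(u/q)$ where $|u/q-s|\lesssim\rho$, and takes it close to the quadric $Q_s=0$.

\begin{proposition}\label{prop:nondiv}
For admissible $f$, every lattice $\Lambda\subset\RR^n$ and $0<\rho\le1$,
\[
\Big(\int_U\hgt(g(s,\rho)\Lambda)^{3/2}ds\Big)^{2/3}\lesssim1+\frac1{\covol\Lambda}+\rho^{c_0}\hgt\Lambda ,
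\]
where $c_0>0$ depends only on $n$ and the admissibility constant.
\end{proposition}

\begin{proof}
Write $Z=f''(s)$. The maps
\[
u_\sigma(q,u,y)=\big(q,\ u+q\sigma,\ y+Z(\sigma,u)+\tfrac12qZ(\sigma,\sigma)\big),\qquad\sigma\in\RR^r,
\]
form a subgroup of $SO(Q_s)$. For bounded $\sigma$, Taylor's formula gives
\begin{equation}\label{eq:cocycle}
g(s+\rho\sigma,\rho)\,g(s,\rho)^{-1}=u_{-\sigma}+O(\rho).
\end{equation}
This proves (a).

For (b) we use \cite[Proposition 5.4]{EMM1}, which states the following. Let $Q=2x_1x_n+\sum_{1<i<n}\pm x_i^2$ have at least three eigenvalues of the same sign, and let $\mathsf K=SO(Q)\cap SO(n)$. If $0<p<2$ and $0<j<n$, then $\int_{\mathsf K}\|a_{1/M}\omega v\|^{-p}d\omega\to0$ as $M\to\infty$, uniformly over decomposable unit vectors $v\in\bigwedge^j\RR^n$.

Since $n\ge5$, a bounded change of variables commuting with $a_\rho$ brings $Q_s$ to this form. The map $\sigma\mapsto\RR u_\sigma e_1$ parametrizes an open part of the projective quadric, on which $\mathsf K$ acts transitively. If $\RR\omega^{-1}e_1=\RR u_\sigma e_1$, then $b=u_{-\sigma}\omega^{-1}$ preserves $\RR e_1$ and $\{y=0\}$. Thus $a_{1/M}b^{\pm1}a_{1/M}^{-1}$ is bounded, and $\|a_{1/M}u_{-\sigma}v\|\asymp\|a_{1/M}\omega v\|$. It follows that $\int_U\|a_{1/M}u_{-\sigma}v\|^{-3/2}d\sigma\to0$, with the same uniformity. By \eqref{eq:cocycle}, (b) holds with $\kappa$ as small as we please, if $M$ is large and then $\rho_0$ is small. Apply Lemma~\ref{lem:iter} with $\gamma<0$.
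\end{proof}

Say that a smooth map $X$ from an open subset of $\RR^r$ to $\RR^n$ is \emph{curved} at $s$ if $X,\p_1X,\dots,\p_rX$ are independent there, and the matrix $(\zeta\cdot\p_i\p_jX)$ is invertible for a nonzero vector $\zeta$ orthogonal to them.

\begin{corollary}\label{cor:upper}
Let $X$ be curved on a compact set $\mathcal S$, and let $0<\rho\le1$. The number of points of any translate of a lattice $\Lambda$ within distance $O(\rho^2)$ of $\{tX(s):1\le t\le2,\ s\in\mathcal S\}$ is
\[
\lesssim\rho^{-r}\Big(1+\frac{\rho^n}{\covol\Lambda}+\rho^c\,\#\{v\in\Lambda:|v|\le\rho\}\Big).
\]
If $X$ depends smoothly on a parameter, the bound is uniform on compact sets of pairs (parameter, $s$) at which $X$ is curved.
\end{corollary}

\begin{proof}
The claim is trivial unless $\rho$ is small. Divide $\mathcal S$ into finitely many small pieces. On each, after a linear change of variables, the cone is $y=qf(u/q)$, with $f$ close in $C^{N_0}$ to $\frac12\sum\pm s_j^2$. The points to be counted then satisfy $q\asymp1$, $u/q\in\frac12U$ and $|y-qf(u/q)|\lesssim\rho^2$. For such a point $x$, the vector $\rho^{-1}g(s,\rho)x$ is bounded whenever $|s-u/q|\le\rho$. Hence their number is $\lesssim\rho^{-r}\int_U\hgt(g(s,\rho)\rho^{-1}\Lambda)\,ds$. Apply Proposition~\ref{prop:nondiv} and \eqref{eq:mink} to $\rho^{-1}\Lambda$. All these choices are stable under small changes of $X$, which gives the uniformity.
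\end{proof}

The second application of Lemma~\ref{lem:iter} is a version of the main mean value estimate of \cite{BGHM}. On $\RR^n\times\RR^n$ put $n_t(v,v')=(v,v'+tv)$ and $d_T(v,v')=(v/T,Tv')$.

\begin{proposition}\label{prop:theta}
If $pn>2$ and $\epsilon>0$, then for every lattice $\Xi\subset\RR^{2n}$ and $T\ge1$,
\[
\int_0^1\hgt(d_Tn_t\Xi)^p\,dt\lesssim T^{pn-2+\epsilon}(\hgt\Xi)^p .
\]
\end{proposition}

\begin{proof}
These maps come from the action of $SL_2(\RR)$ on $\RR^2\otimes\RR^n$. Each exterior power is a sum of irreducible representations of highest weight $w\le n$. Let $v\ne0$ lie in one of these. The coordinate of $n_\sigma v$ which $d_T$ multiplies by $T^w$ is a polynomial $\Pi(\sigma)$ of degree at most $w$ and of norm $\asymp\|v\|$. Let $\mathcal Z$ consist of $0$ and the real parts of its zeros. Since $n_{\sigma'}d_T=d_Tn_{\sigma'/T^2}$, we have for $|\sigma|\le1$
\[
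\|d_Tn_\sigma v\|\gtrsim T^w\sup_{|\sigma'|\le1}|\Pi(\sigma+\sigma'/T^2)|\gtrsim\big(T^{-1}+T\dist(\sigma,\mathcal Z)\big)^w\|v\|,
\]
where the last step follows by factoring $\Pi$. Therefore
\[
\int_{-1}^1\|d_Tn_\sigma v\|^{-p}d\sigma\lesssim T^{pn-2}\|v\|^{-p}.
\]
Taking the largest irreducible component extends this to all $v$. Thus the family $(t,\rho)\mapsto d_{\rho^{-1/2}}n_t$ satisfies (a), and (b) with $\kappa=CM^{(pn-2)/2}$. For $M$ large, Lemma~\ref{lem:iter} applies with $\gamma=(pn-2+\epsilon)/2$. Take $\rho=T^{-2}$.
\end{proof}

\section{Lattice points near a cone}\label{sec:count}

For admissible $f$, put
\[
\Psi(q,u,y)=qy-q^2f(u/q),\qquad \mathcal P_f(s)=\inf_\ell\big\|f'''(s)(v,v,v)-\ell(v)f''(s)(v,v)\big\| .
\]
The infimum is over linear forms $\ell$, and the norm is a fixed norm on cubic forms in $v$.

\begin{theorem}\label{thm:count}
Let $f$ be admissible, let $B\ge2$ and $K\ge1$, and suppose that $\mathcal P_f\ge1/B$ on $U$. Let $\Lambda\subset\RR^n$ be a lattice of covolume one with $\hgt\Lambda\le B$, and let $\xi\in\RR^n$. Let $w$ be supported in $[1/B,B]\times\frac12U\times[-B,B]$, with $\|w\|_{C^{N_0}}\le B$, and put $W(x)=w(q/K,u/q,\Psi(x))$. Then
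\[
\sum_{x\in\Lambda+\xi}W(x)=\int_{\RR^n}W(x)\,dx+O(B^CK^{n-2-c}).
\]
\end{theorem}

Throughout the proof we put
\[
T=K^{1/3},\qquad\rho=T^{-2},\qquad A=T^\eta .
\]
We choose a large constant $C_*$, then a small $\eta>0$, and then $N_0$, all depending only on $n$. Both the sum and the integral are trivially $O(B^CK^n)$. We may therefore assume that $T$ is large and that $B\le A^{1/2}$.

Call a pair $(\Gamma,Q)$, consisting of a lattice and a quadratic form, \emph{resonant} if there are $\lambda\in\RR$ and a nonzero quadratic form $M$, integer valued on $\Gamma$, such that
\[
|\lambda|\le A^{C_*},\qquad\|M-\lambda Q\|\le A^{C_*}/T .
\]
We need two lemmas.

\begin{lemma}\label{lem:local}
Let $Q=Q_s$ for some $s\in U$. Let $\Gamma\subset\RR^n$ have covolume one and $\hgt\Gamma\le A$, and suppose that $(\Gamma,Q)$ is not resonant. Let $b(v,z)$ be supported where $|v|+|z|\lesssim B^C$, with $C^{N_0-3}$ norm $O(B^C)$. Then, for every $\xi$,
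\[
\sum_{v\in\Gamma+\xi}b(v/T,Q(v))=\int b(v/T,Q(v))\,dv+O(B^CT^{n-2}/A).
\]
\end{lemma}

\begin{lemma}\label{lem:rare}
Put $\Lambda_s=g(s,\rho)\Lambda$. The set $\mathcal E$ of $s\in U$ such that $\hgt\Lambda_s\le A$ and $(\Lambda_s,Q_s)$ is resonant has measure $O(T^{-1/48})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:count} assuming Lemmas \ref{lem:local} and \ref{lem:rare}]
Let $\chi\ge0$ be smooth, supported in the unit ball of $\RR^r$, with integral one. Then
\[
W=\rho^{-r}\int_UW_s\,ds,\qquad W_s(x)=\chi\Big(\frac{u/q-s}\rho\Big)W(x).
\]
Write $v=(q',u',y')=g(s,\rho)x$. Then $q/K=q'/T$ and $u/q=s+\rho u'/q'$. Also
\[
\Psi(x)=Q_s(v)-\rho^{-2}q'^2\,\mathcal R_s(\rho u'/q'),
\]
where $\mathcal R_s$ is the remainder in the second order Taylor expansion of $f$ at $s$. On the support of $W_s$, the last term is $\rho T^2=1$ times a function of $v/T$ whose $C^{N_0-3}$ norm is $O(B^C)$. Moreover $|v|\lesssim B^CT$ there. Inserting a cutoff in $y'/T$, we find that $W_s(x)=b_s(v/T,Q_s(v))$, with $b_s$ as in Lemma~\ref{lem:local}.

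Let $\mathcal E'=\mathcal E\cup\{s:\hgt\Lambda_s>A\}$. Since $\rho^{-r}T^{n-2}=K^{n-2}$, the points $s\notin\mathcal E'$ contribute $O(B^CK^{n-2}/A)$ to the difference between the sum and the integral. By Lemma~\ref{lem:rare} and Proposition~\ref{prop:nondiv},
\[
|\mathcal E'|\lesssim T^{-1/48}+(B/A)^{3/2}\lesssim K^{-c}.
\]
Hence $\mathcal E'$ contributes $O(B^CK^{n-2-c})$ to the integral.

To bound its contribution to the sum, we pass to the scale $1/K$. If $W(x)\ne0$ and $|s'-u/q|\le1/K$, then $|g(s',1/K)x|\lesssim B^C$. Therefore
\[
\sum_{x\in\Lambda+\xi}|W_s(x)|\lesssim B^CK^r\int_{s'\in U,\ |s'-s|\le2\rho}\hgt(g(s',1/K)\Lambda)\,ds' .
\]
Multiply by $\rho^{-r}$ and integrate over $\mathcal E'$. By H\"older's inequality and Proposition~\ref{prop:nondiv}, the result is $O(B^CK^{n-2}|\mathcal E'|^{1/3})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Write $Q(v)=\frac12Sv\cdot v$ with $S$ symmetric, and $b(v,z)=\int b_t(v)e(tz)\,dt$. The sum is $\int\theta(t)\,dt$ and the integral is $\int\theta_0(t)\,dt$, where
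\[
\theta(t)=\sum_{v\in\Gamma+\xi}b_t(v/T)e(tQ(v)),\qquad\theta_0(t)=\int b_t(v/T)e(tQ(v))\,dv .
\]

Suppose that $|t|\le T^{-3/2}$. The summand then has derivatives of order $j$ bounded by $O(B^CT^{-j/2})$, and the points of $\Gamma^*$ are $1/A$-separated. Poisson summation gives $\theta-\theta_0=O(B^CT^n(AT^{-1/2})^{4n})=O(B^C)$. Next, $|\theta_0(t)|\lesssim B^C|t|^{-n/2}$, so the range $|t|>T^{-3/2}$ contributes $O(B^CT^{3(n-2)/4})$ to $\int\theta_0$. Finally, $|\theta(t)|\lesssim B^CAT^n|t|^{-j}$ for $j\le N_0-3$. So the range $|t|>A$ is acceptable if $N_0\ge6+2/\eta$. It remains to bound the integral of $|\theta|$ over
\[
\mathfrak m=\{t:\ T^{-3/2}\le|t|\le A\}.
\]

In $|\theta(t)|^2$, write the two summation variables as $v+z$ and $v$, and apply Poisson summation in $v$. This gives
\begin{equation}\label{eq:weyl}
|\theta(t)|^2\lesssim B^CT^n\sum_{z\in\Gamma,\ |z|\lesssim B^CT}\ \sum_{z^*\in\Gamma^*}(1+T|tSz+z^*|)^{-2n-1}\lesssim B^CT^n\hgt\Xi_t,
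\end{equation}
where $\Xi_t=d_Tn_t(\Gamma\times S^{-1}\Gamma^*)$. For $|t_0|\lesssim A$, the lattice $n_{t_0}(\Gamma\times S^{-1}\Gamma^*)$ has height $O(A^{2n+2})$. Take $p=9/20$, so that $pn>2$. Proposition~\ref{prop:theta}, applied with $\epsilon=\eta$ on $O(A)$ unit intervals, gives
\begin{equation}\label{eq:mean}
\int_{\mathfrak m}(\hgt\Xi_t)^{9/20}dt\lesssim A^{2n+4}T^{9n/20-2}.
\end{equation}
Put $A_1=A^{20(2n+5)}$. We claim that
\begin{equation}\label{eq:sup}
\hgt\Xi_t\le T^n/A_1\quad\text{for }t\in\mathfrak m .
\end{equation}
Since $\frac12=\frac9{20}+\frac1{20}$, the bounds \eqref{eq:weyl}--\eqref{eq:sup} give $\int_{\mathfrak m}|\theta|\lesssim B^CT^{n-2}/A$, as required.

To prove the claim, note that by \eqref{eq:mink}, $\hgt\Xi_t$ is at most a constant times the number of pairs $(z,z^*)\in\Gamma\times\Gamma^*$ with $|z|\le T$ and $|tSz-z^*|\lesssim1/T$. There are $O(A(1+|t|T)^n)$ choices of $z^*$, and for each of them $O(A(1+(|t|T)^{-1})^n)$ choices of $z$. If $|t|\le T^{-1/2}$, the product is $O(A^2T^{n/2})$, and \eqref{eq:sup} holds.

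Suppose that \eqref{eq:sup} fails for some $t\in\mathfrak m$ with $|t|>T^{-1/2}$. Each $z$ determines $z^*$, so there are $\gtrsim T^n/A_1$ such vectors $z$. Let $1\le Y\le T$. Some cube of side $Y$ contains $\gtrsim Y^n/A_1$ of them. Subtracting one from the others gives $\gtrsim Y^n/A_1$ vectors $z\in\Gamma$ with
\[
|z|\lesssim Y,\qquad\dist(tSz,\Gamma^*)\lesssim1/T .
\]
By \eqref{eq:mink}, a hyperplane through the origin contains only $O(AY^{n-1})$ of these. Taking $Y=A^2A_1$, we find $n$ independent ones $z_1,\dots,z_n$. They generate a subgroup of index $m\lesssim Y^n$ in $\Gamma$.

Let $S'$ be the linear map sending each $z_i$ to the point of $\Gamma^*$ nearest to $tSz_i$. Cramer's rule gives $\|S'-tS\|\lesssim Y^{n-1}/T$. The form $M(v)=mS'v\cdot v$ is integer valued on $\Gamma$, and
\[
\|M-2mtQ\|\lesssim Y^{2n}/T,\qquad T^{-1/2}\le|2mt|\lesssim AY^n .
\]
Choose $C_*$ so that $A^{C_*}=AY^{2n}$. For $\eta$ small we have $M\ne0$, so $(\Gamma,Q)$ is resonant. This contradiction proves \eqref{eq:sup}.
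\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rare}]
Let $\mathcal M$ be the lattice of quadratic forms which are integer valued on $\Lambda$. For $M\in\mathcal M$, put $M_s=M\circ g(s,\rho)^{-1}$. Let $\lambda_M(s)$ be the coefficient of $qy$ in $M_s$, and consider the vector valued function
\[
Z_M(s)=\Big(\lambda_M(s),\ T\big(M_s-\lambda_M(s)Q_s\big)\Big).
\]
If $\eta$ is small, then for each $s\in\mathcal E$ there is a primitive $M\in\mathcal M$ with $|Z_M(s)|\le T^{1/12}$.

For $s\in\mathcal E$, the lattice $\Lambda_s$ has a basis of vectors of length $O(A)$, and in this basis every $M_s$ has integer coefficients. Hence $\|M_s\|\gtrsim A^{-2}$ if $M\ne0$, and $\|M_s\wedge M'_s\|\gtrsim A^{-4}$ if $M,M'$ are independent. On the other hand, $\|M_s\wedge M'_s\|\lesssim|Z_M(s)||Z_{M'}(s)|/T$. Therefore
\begin{equation}\label{eq:unique}
\text{if $s\in\mathcal E$ and $|Z_M(s)|,|Z_{M'}(s)|\le T^{1/3}$, then $M$ and $M'$ are proportional.}
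\end{equation}

Fix $s\in\mathcal E$ and its primitive form $M$. The lower bound on $\|M_s\|$ gives $|\lambda_M(s)|\gtrsim A^{-2}$. Also $\|M\|\lesssim T^{1/12}\rho^{-2}\le T^5$. Put $\pi_M(s')=M(1,s',f(s'))$. The derivatives of order $13$ of $\pi_M$ are $O(T^5)$, and those of $Z_M$ are $O(T^{10})$. So on the ball $|s'-s|\le1/T$, these functions differ from their Taylor polynomials of degree $12$ by $O(T^{-8})$ and $O(T^{-3})$ respectively.

We claim that $|Z_M|>T^{1/3}$ somewhere on this ball. The coefficient of $q^2$ in $M_{s'}$ is $\rho^{-2}\pi_M(s')$. If the claim were false, $\pi_M$ and its Taylor polynomial would be $O(T^{-4})$ on the ball. The cubic term of that polynomial would then have norm $O(1/T)$. Now let $\lambda_M(s)qy+\ell(u)y$ be the part of $M\circ L_s$ which is linear in $y$. Since
\[
\pi_M(s+v)=(M\circ L_s)\big(1,\ v,\ f(s+v)-f(s)-f'(s)v\big),
\]
the cubic term is
\[
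\tfrac16\lambda_M(s)f'''(s)(v,v,v)+\tfrac12\ell(v)f''(s)(v,v).
\]
Its norm is at least $|\lambda_M(s)|\mathcal P_f(s)/6\gtrsim A^{-3}$. This proves the claim.

There is therefore a closed ball $\mathcal B_s$, centred at $s$ and of radius at most $1/T$, on which the maximum of $|Z_M|$ equals $T^{1/3}$. By \eqref{eq:unique}, the primitive form belonging to any point of $\mathcal E\cap\mathcal B_s$ is $\pm M$. Thus $|Z_M|\le T^{1/12}$ on $\mathcal E\cap\mathcal B_s$. By the Remez inequality \cite{BG}, a polynomial of degree $12$ is smaller than $\epsilon$ times its maximum modulus on at most a fraction $O(\epsilon^{1/12})$ of a ball. Hence $|\mathcal E\cap\mathcal B_s|\lesssim T^{-1/48}|\mathcal B_s|$. By Vitali's lemma, $\mathcal E$ is covered by balls $\mathcal B_s$ whose concentric fifths are disjoint. Summing over these proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
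We count the points of $\ZZ^n$ with $K\le q\le2K$, $u/q\in\Omega$ and $|\Psi|\le q\delta$. Divide $\Omega$ into finitely many small cubes. For each, a fixed linear change of variables of determinant one makes $f$ admissible, and takes the cube into the interior of $\frac12U$. Let $c_1$ denote the exponent to be chosen in Theorem~\ref{thm:rational}. Apply Theorem~\ref{thm:count} to smooth majorants and minorants with margin $K^{-2c_1}$ in the variables $(q/K,u/q,\Psi)$. Here $B\lesssim K^{Cc_1}$ and the main term is $\gtrsim K^{n-2-c_1}$, so the error is negligible if $c_1$ is small.
\end{proof}

\section{Correlations}\label{sec:corr}

We state the result for general sequences, so that it also covers the ball.

\begin{proposition}\label{prop:corr}
Let $J$ lie in the interior of a compact interval $J'\subset(0,\infty)$. Let $G,G_1\in C^\infty(J')$ be real, with $G''$ nowhere zero, and let $a\in\RR$. Suppose that the points $x_l$, where $\nu=l+a$ and $\nu/k\in J$, depend measurably on $k$ and satisfy \eqref{eq:wkb} up to an additive constant. Then \eqref{eq:pair} and \eqref{eq:triple} hold.
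\end{proposition}

Put $y_\nu(k)=kG(\nu/k)$ and $\tau(\alpha)=G(\alpha)-\alpha G'(\alpha)$. In the scattering problem, $\tau$ is a multiple of the sojourn time. We have
\begin{equation}\label{eq:tau}
y_\nu'(k)=\tau(\nu/k),\qquad\tau'(\alpha)=-\alpha G''(\alpha)\ne0 .
\end{equation}
We apply $G$ and $\tau$ to vectors componentwise. For $r=2,3,4$ respectively, let $D$ be the matrix
\[
\begin{pmatrix}-1&1\end{pmatrix},\qquad\begin{pmatrix}-1&1&0\\-1&0&1\end{pmatrix},\qquad\begin{pmatrix}-1&1&0&0\\0&0&-1&1\end{pmatrix},
\]
and let $r'$ be its number of rows. Call $\alpha\in(J')^r$ \emph{$B$-separated} if $|\alpha_i-\alpha_j|\ge1/B$ for all $i\ne j$ when $r\le3$, and for $(i,j)=(1,2)$ and $(3,4)$ when $r=4$. The first lemma treats separated angular momenta, and the second treats nearby ones.

\begin{lemma}\label{lem:sep}
Let $B\ge2$. Let $F(t,\alpha,z)$ be supported where $\frac12\le t\le3$, $\alpha$ is $B$-separated and lies in a fixed compact subset of the interior of $(J')^r$, and $|z|\le B$. Suppose that $\|F\|_{C^{N_0}}\le B$. Then
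\begin{multline*}
\int\sum_{\nu\in(\ZZ+a)^r,\ m\in\ZZ^{r'}}F\Big(\frac kK,\frac\nu k,k\big(kDG(\nu/k)-m\big)\Big)dk\\
=\iiint k^{r-r'}F(k/K,\alpha,z)\,d\alpha\,dz\,dk+O(B^CK^{r-r'+1-c}).
\end{multline*}
\end{lemma}

\begin{lemma}\label{lem:near}
Fix $C_0$, and let $0<\delta<1$. For $j=2,3$, let $\mathcal N_j(k)$ count the $j$-tuples of distinct $\nu_i\in(\ZZ+a)\cap kJ$ such that the $y_{\nu_i}(k)$ are within $C_0/k$ of each other modulo $1$, and two of the $\nu_i$ differ by at most $\delta k$. Then
\[
\int_K^{2K}\mathcal N_j(k)\,dk\lesssim K^2(\delta+K^{-c}).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:corr} assuming Lemmas \ref{lem:sep} and \ref{lem:near}]
Put $\alpha_i=\nu_i/k$ and $z=k(y_{\nu_2}-y_{\nu_1}-m)$. With the representatives given by \eqref{eq:wkb},
\[
N(x_{l_2}-x_{l_1}-m)=|J|\big(z+G_1(\alpha_2)-G_1(\alpha_1)\big)+O(1/k)
\]
whenever either side is bounded. The region
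\[
\big\{(\alpha,z)\in J^2\times\RR:\ |J|(z+G_1(\alpha_2)-G_1(\alpha_1))\in I\big\}
\]
has volume $|J||I|$. Let $\delta=K^{-\epsilon}$. Take a smooth minorant and majorant of the indicator function of this region, with margin $\delta$ and values in $[0,1]$. Multiply them by a cutoff which vanishes for $|\alpha_1-\alpha_2|\le\delta/2$ and equals $1$ for $|\alpha_1-\alpha_2|\ge\delta$. The resulting functions $F^\pm$ have integrals $\mu^\pm=|J||I|+O(\delta)$ and $C^{N_0}$ norms $O(\delta^{-N_0})$. Put $Z^\pm(k)=k^{-1}\sum_{\nu_1,\nu_2,m}F^\pm(\alpha,z)$. For $K\le k\le2K$,
\[
Z^-(k)\le\frac NkR_2(k;I)\le Z^+(k)+\frac{\mathcal N_2(k)}k .
\]

Let $\omega\in C_c^\infty((\frac12,3))$ be nonnegative and equal to $1$ on $[1,2]$. Expand the square below, and apply Lemma~\ref{lem:sep} with $r=4$ to $(Z^\pm)^2$ and with $r=2$ to $Z^\pm$. The main terms cancel, leaving
\[
\int\omega(k/K)\big(Z^\pm(k)-\mu^\pm\big)^2dk\lesssim\delta^{-C}K^{1-c}.
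\]
Together with Lemma~\ref{lem:near} and the Cauchy--Schwarz inequality, this proves \eqref{eq:pair} if $\epsilon$ is a small absolute constant.

For triples, the corresponding region in $J^3\times\RR^2$ has volume $|J||I||I'|$. Smooth its indicator function in the same way, cutting off all three diagonals, and smooth also the condition $1\le k/K\le2$. Lemma~\ref{lem:sep} with $r=3$ and Lemma~\ref{lem:near} then give \eqref{eq:triple}, with error $O(\delta+\delta^{-C}K^{-c})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
We may assume that $K$ exceeds a large power of $B$, since otherwise the estimate is trivial. By a partition of unity, we may confine $\alpha$ to a cube about a $B$-separated point $\alpha^0$, whose side is any fixed negative power of $B$ times a small constant. Write $x=(\nu,m)$ and $\mathbf e(k,x)=kDG(\nu/k)-m$. The left side is $\sum_x\widetilde W(x)$, where
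\[
\widetilde W(x)=K\int F\big(t,\nu'/t,K^2t\,\mathbf e(t,x')\big)\,dt,\qquad x'=(\nu',m')=x/K .
\]
The main term on the right is $\int\widetilde W\,dx$. By \eqref{eq:tau}, $\p_t\mathbf e=D\tau(\nu'/t)$, and each component of this has modulus $\gtrsim1/B$.

If $r=2$, take $K^2\mathbf e$ as the variable of integration. This shows that $K\widetilde W$ is a function of $x/K$ with bounded support and $C^1$ norm $O(B^C)$. Its Riemann sum gives the result, with error $O(B^CK)$.

Now let $r=3$ or $4$, and $n=r+2$. We reduce to Theorem~\ref{thm:count} for the cone
\[
\mathcal C=\{k(\alpha,DG(\alpha)):\ k>0,\ \alpha\text{ near }\alpha^0\}.
\]

\smallskip
\noindent\textit{Step 1: the cubic term.}
Let $D_1,D_2$ be the rows of $D$. Put $p_i=D_i\cdot\tau(\alpha^0)$ and $\gamma=p_1D_2-p_2D_1$, so that
\[
\gamma=(p_2-p_1,-p_2,p_1)\quad\text{or}\quad\gamma=(p_2,-p_2,-p_1,p_1).
\]
By separation, all the $|p_i|$ and $|\gamma_j|$ are $\gtrsim1/B$. Put $\bar m_i=m_i-\sum_jD_{ij}G'(\alpha_j^0)\nu_j$, and use the linear coordinates
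\[
q=\bar m_1/p_1,\qquad u=\nu-q\alpha^0,\qquad y=p_1\bar m_2-p_2\bar m_1 .
\]
Let $\phi_j=G(\alpha_j^0+s_j)-G(\alpha_j^0)-G'(\alpha_j^0)s_j$. The point of $\mathcal C$ with $k=1$ and $\alpha=\alpha^0+s$ has
\[
q=1+\frac{D_1\cdot\phi}{p_1},\qquad u=s-\frac{D_1\cdot\phi}{p_1}\,\alpha^0,\qquad y=\gamma\cdot\phi .
\]
Write $G_j''=G''(\alpha^0_j)$, and similarly $G_j'''$. With $v=u/q$ we obtain $s=v+\lambda(v)\alpha^0+O(|v|^3)$, where $\lambda(v)=(G_2''v_2^2-G_1''v_1^2)/(2p_1)$. Thus $\mathcal C$ is the graph $y=qf(u/q)$, with
\begin{equation}\label{eq:cubic}
f(v)=\frac12\sum_j\gamma_jG_j''v_j^2+\frac16\sum_j\gamma_jG_j'''v_j^3+\lambda(v)\sum_j\gamma_jG_j''\alpha_j^0v_j+O(|v|^4).
\end{equation}
The quadratic part is nondegenerate. Subtract from the cubic part the product of the quadratic part and a linear form $\sum\ell_jv_j$. The coefficients of $v_1v_3^2$ and $v_1v_2^2$ in the difference are
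\[
-\tfrac12G_3''\gamma_3\ell_1\qquad\text{and}\qquad\tfrac12G_2''\big(\gamma_1G_1''\alpha_1^0/p_1-\gamma_2\ell_1\big).
\]
Whatever $\ell_1$ is, one of them has modulus $\gtrsim B^{-C}$. Hence $\mathcal P_f(0)\gtrsim B^{-C}$, regardless of the values of $G'''$.

The derivatives of $f$ up to order $N_0$ are $O(B^C)$ on a ball of radius $\gtrsim B^{-C}$. So the lower bound on $\mathcal P_f$ persists on a smaller ball of this kind. Substitute $v_j=\epsilon|\gamma_jG_j''|^{-1/2}s_j$ and divide $f$ by $\epsilon^2$, where $\epsilon$ is a small multiple of a large negative power of $B$. This is a linear change of $(u,y)$. The new function $f$ is close in $C^{N_0}([-1,1]^r)$ to $\frac12\sum\pm s_j^2$. It is therefore admissible, and it still satisfies $\mathcal P_f\gtrsim B^{-C}$. After a further dilation, $\ZZ^n$ has become a lattice of covolume one and height $O(B^C)$. If the partition of unity is fine enough, then $u/q\in\frac12U$ on the support of $\widetilde W$.

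\smallskip
\noindent\textit{Step 2: the weight.}
Write $x'=(q',u',y')$ in the new coordinates. Since $|\p_t\mathbf e_1|\gtrsim1/B$, the functions $(q',u'/q',\Psi(x'),\mathbf e_1)$ are coordinates in $(t,x')$ near the relevant part of $\{\mathbf e=0\}$. In these coordinates that set is $\{\mathbf e_1=\Psi=0\}$. Hence $\mathbf e_2=b_1\mathbf e_1+b_2\Psi$, with $b_1,b_2$ smooth. Since $\p_m\mathbf e$ is minus the identity, $|b_2|\gtrsim B^{-C}$. All these functions and changes of coordinates have derivatives $O(B^C)$. Put $z=\Psi(x)=K^2\Psi(x')$, and integrate in $\zeta=K^2\mathbf e_1$:
\[
K\widetilde W(x)=\int F\big(t,\ \nu'/t,\ t(\zeta,b_1\zeta+b_2z)\big)\,|\p_t\mathbf e_1|^{-1}d\zeta .
\]
Here $t,\nu',b_1,b_2$ and $\p_t\mathbf e_1$ are smooth functions of $(q/K,u/q,z/K^2,\zeta/K^2)$. On the support, $|\zeta|+|z|\lesssim B^C$.Thus $K\widetilde W$ has the form required in Theorem~\ref{thm:count}, with $O(B^C)$ in place of $B$. That theorem gives the error $O(B^CK^{r-1-c})$.
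\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:near}]
Fix $\nu_1\ne\nu_2$. The $k\in[K,2K]$ with $\nu_1,\nu_2\in kJ$ form an interval. On it, by \eqref{eq:tau}, $y_{\nu_2}-y_{\nu_1}$ is monotone with derivative of size $|\nu_2-\nu_1|/K$. It therefore comes within $O(1/K)$ of $O(|\nu_2-\nu_1|)$ integers, and
\begin{equation}\label{eq:time}
\text{it stays within $O(1/K)$ of each of them for a time $O(1/|\nu_2-\nu_1|)$.}
\end{equation}
Each pair thus contributes $O(1)$. There are $O(\delta K^2)$ pairs, which settles the case $j=2$.

For $j=3$, label the indices so that $h_2=\nu_2-\nu_1$ and $h_3=\nu_3-\nu_1$ have opposite signs and $|h_2|\le|h_3|$. Decompose dyadically according to $\delta_i\le|h_i|/k<2\delta_i$. Then $1/K\lesssim\delta_2\le\delta_3\lesssim1$ and $\delta_2\le\delta$. Put
\[
\mu=\delta_2/\delta_3,\qquad\rho=K^{-1}(\delta_2\delta_3)^{-1/2}.
\]
If $\rho\ge K^{-1/4}$, there are $O(K^{3/2})$ triples, each contributing $O(1)$. There are $O(\log^2K)$ dyadic ranges, so these terms are acceptable. Assume from now on that $\rho<K^{-1/4}$.

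Cover $J$ by $O(1/\delta_3)$ intervals of length $\delta_3$, and suppose that $\alpha_1=\nu_1/k$ lies in the one centred at $\alpha_0\in J$. Write $\nu_i/k=\alpha_0+\delta_3t_i$, where
\[
t_1=s_1,\quad t_2=s_1+\mu s_2,\quad t_3=s_1+s_3,\qquad|s_1|\le1,\quad1\le|s_2|,|s_3|\le2,\quad s_2s_3<0 .
\]
Let $m_i$ be the integer nearest to $y_{\nu_i}-y_{\nu_1}$. The point
\[
\frac1K\Big(\nu_1,\ \frac{h_2}{\delta_2},\ \frac{h_3}{\delta_3},\ \frac{m_2-G'(\alpha_0)h_2}{\delta_2\delta_3},\ \frac{m_3-G'(\alpha_0)h_3}{\delta_3^2}\Big)
\]
lies in a translate of a lattice $\Lambda$ of covolume $K^{-5}\delta_2^{-2}\delta_3^{-4}$. It is within $O(\rho^2)$ of $(k/K)X(s)$, where
\[
X(s)=\Big(\alpha_1,\ s_2,\ s_3,\ \frac1\mu\int_{t_1}^{t_2}\psi,\ \int_{t_1}^{t_3}\psi\Big),\qquad\psi(t)=\frac{G'(\alpha_0+\delta_3t)-G'(\alpha_0)}{\delta_3}.
\]

The map $X$ extends smoothly to $\mu=0$ and to $\delta_3=0$. We check that it is curved on the whole compact set of $(\alpha_0,\delta_3,\mu,s)$, these limits included. We have $\p_2X=(0,1,0,\psi(t_2),0)$ and $\p_3X=(0,0,1,0,\psi(t_3))$. The vector $X-s_2\p_2X-s_3\p_3X$ begins with $(\alpha_1,0,0)$. Integration by parts gives
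\[
\alpha_1\p_1X-\delta_3(X-s_2\p_2X-s_3\p_3X)=(0,0,0,a_2,a_3),
\]
where
\[
a_2=\frac1\mu\int_{t_1}^{t_2}(\alpha_0+\delta_3t)\psi'(t)\,dt,\qquad a_3=\int_{t_1}^{t_3}(\alpha_0+\delta_3t)\psi'(t)\,dt .
\]
Since $\psi'(t)=G''(\alpha_0+\delta_3t)$ and $s_2s_3<0$, the numbers $a_2,a_3$ are nonzero and of opposite signs. So $X$ and its first derivatives are independent. They have a normal vector $\zeta$ whose last two components $(\zeta_4,\zeta_5)=(a_3,-a_2)$ have the same sign. For $\mu>0$, the Hessian of $\zeta\cdot X$, with $\zeta$ held fixed, is diagonal in $(t_1,t_2,t_3)$. Returning to the variables $s$, we obtain
\[
\det(\zeta\cdot\p_i\p_jX)=-\zeta_4\zeta_5(\zeta_4+\mu\zeta_5)\,\psi'(t_1)\psi'(t_2)\psi'(t_3)\ne0 .
\]
The formula remains true at $\mu=0$ by continuity. Thus Corollary~\ref{cor:upper} applies uniformly.

Choosing the five integer coordinates in turn, we find
\[
\#\{v\in\Lambda:|v|\le\rho\}\lesssim(1+\rho K)(1+\rho\delta_2K)(1+\rho\delta_3K)(1+\rho\delta_2\delta_3K)(1+\rho\delta_3^2K)\lesssim\frac{\rho K}\mu .
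\]
The number of possible $(\nu_1,h_2,h_3,m_2,m_3)$ is therefore
\[
\lesssim K^3\big((\delta_2\delta_3)^{3/2}+\delta_2\delta_3^3+\rho^c\delta_3^2\big).
\]
By \eqref{eq:time}, each occurs for a set of $k$ of measure $O(1/(\delta_3K))$. Summing over $\alpha_0$, the dyadic range contributes
\[
O\big(K^2(\delta_2^{3/2}\delta_3^{-1/2}+\delta_2\delta_3+K^{-c})\big).
\]
The sum over $\delta_3\ge\delta_2$ and $\delta_2\le\delta$ is $O(K^2(\delta+K^{-c}))$, with a smaller $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
By Lemma~\ref{lem:wkb} and \eqref{eq:twist}, Proposition~\ref{prop:corr} applies with $a=(d-2)/2$ and $J'$ slightly larger than $J$. This proves the theorem.

Markov's inequality and a diagonal argument give a set $\mathcal K$ of density one on which $R_2(k;I)\to|I|$ for all intervals with rational endpoints. The general case follows by monotonicity in $I$. Finally, $Z-\frac12Z(Z-1)\le\mathbf 1_{Z\ge1}\le Z$ for every integer $Z\ge0$. Taking $Z$ to be the number of $l'\ne l$ with $x_{l'}-x_l\in[0,s/N]+\ZZ$, we get
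\[
0\le R_2(k;[0,s])-\mathcal G(k;s)\le\tfrac12R_3(k;[0,s],[0,s]).
\]
Now use \eqref{eq:pair} and \eqref{eq:triple}.
\end{proof}

\section{Examples of potentials that satisfy the hypotheses}\label{sec:examples}

\begin{proposition}
Condition \eqref{eq:nt} holds if $V'\le0$. Suppose that $V\not\equiv0$ satisfies \eqref{eq:nt}, and let $R$ be the radius of the convex hull of its support. Then $\Sigma'$ does not vanish identically on $(0,R)$. If $V$ is real analytic on $(0,R)$, the zeros of $\Sigma'$ in $(0,R)$ are isolated.
\end{proposition}

\begin{proof}
The first claim follows from $P'=2P/r-r^2V'$. Next put $\psi(\alpha)=\log(r_\alpha/\alpha)$. This function is smooth on $(0,\infty)$ and vanishes for $\alpha\ge R$. Changing variables in \eqref{eq:G} and integrating by parts gives
\[
\pi G(\alpha)=-\int_\alpha^\infty\frac{\psi(s)\,s\,ds}{\sqrt{s^2-\alpha^2}}=-\int_0^\infty\psi\big(\sqrt{\alpha^2+t^2}\big)\,dt .
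\]
If $\Sigma'=2\pi G''$ vanishes on $(0,R)$, then $G\equiv0$. Abel's inversion formula then gives $\psi\equiv0$, that is, $V\equiv0$.

If $V$ is analytic on $(0,R)$, so is $\psi$. Split the integral at a point $s_1\in(\alpha,R)$. The second form shows that the part $s<s_1$ is analytic in $\alpha$, and the first shows the same for the part $s>s_1$. So $G$ is analytic on $(0,R)$.
\end{proof}

For example, let $b>0$, and let $V(r)=b\,e^{1/(r^2-R^2)}$ for $r<R$ and $V(r)=0$ otherwise. Theorem~\ref{thm:main} applies to every compact interval in $(0,R)$ avoiding a discrete set. By \cite[Proposition 5.1]{DGHH}, that set is empty when $b$ is large.

\section{Scattering by the ball}

We prove Theorem~\ref{thm:ball}. By scaling we may take $R=1$. Let $\vartheta_\nu(k)$ be a continuous argument of $H^{(1)}_\nu(k)$, so that $x_l=\frac12-\vartheta_\nu(k)/\pi$. By \eqref{eq:debye} at $r=1$, the expansion \eqref{eq:wkb} holds up to a constant on compact subintervals of $(0,1)$, with
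\[
\pi G(\alpha)=\alpha\arccos\alpha-\sqrt{1-\alpha^2},\qquad\pi G''(\alpha)=-(1-\alpha^2)^{-1/2}\ne0 .
\]
Proposition~\ref{prop:corr} and the proof of Corollary~\ref{cor:main} give the first part of the theorem.

For the second part we must control the two ends of the range. Put $\mathsf M=|H_\nu^{(1)}(k)|^2$, and let $K_0$ be the modified Bessel function. The Wronskian relation and the formulas of \cite[\S13.73]{Wa} state that $\p_k\vartheta_\nu=2/(\pi k\mathsf M)$ and
\[
\mathsf M=\frac8{\pi^2}\int_0^\infty K_0(2k\sinh t)\cosh(2\nu t)\,dt,\qquad\mathsf M\,\p_\nu\vartheta_\nu=-\frac4\pi\int_0^\infty K_0(2k\sinh t)e^{-2\nu t}dt .
\]
We claim that, for large $k$ and $0\le\nu\le k+d$,
\begin{equation}\label{eq:bessel}
|\p_\nu\vartheta_\nu|\le\frac\pi2,\qquad|\p_k\vartheta_\nu|\lesssim1,\qquad-\p_\nu\p_k\vartheta_\nu\gtrsim\frac\nu{k^2}.
\end{equation}
The first bound is immediate. The second holds because $\mathsf M\ge|H_0^{(1)}(k)|^2\gtrsim1/k$.

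For the third, put $t_0=(|k-\nu|+k^{1/3})^{-1}\gtrsim1/k$. Recall that $K_0(y)\lesssim y^{-1/2}e^{-y}$ for all $y>0$, and that the reverse bound holds for $y\gtrsim1$. We have $k\sinh t-\nu t\ge ct/t_0-C$, so $\mathsf M\lesssim(t_0/k)^{1/2}$. On $[t_0,2t_0]$ we have $k\sinh t-\nu t\lesssim1$ and $\sinh(2\nu t)\gtrsim(\nu/k)e^{2\nu t}$. Hence $\p_\nu\mathsf M\gtrsim(\nu/k)\,t_0(t_0/k)^{1/2}$. It follows that $\p_\nu\mathsf M/\mathsf M^2\gtrsim(\nu/k)(kt_0)^{1/2}\gtrsim\nu/k$, which completes the proof of \eqref{eq:bessel}.

Fix a small $\delta>0$, and let $K$ be large. Consider $l<l'$, with orders $\nu<\nu'$, on the interval of $k\in[K,2K]$ where $l'\le k$. By \eqref{eq:bessel}, the function $x_l-x_{l'}$ is monotone and is $O(\nu'-\nu)$. It stays within $O(1/K)$ of any given integer for a time $O(K/(\nu'^2-\nu^2))$. So this pair is counted in $R_2$ for a set of $k$ of measure $O(K/(\nu+\nu'))$. The sum of these measures over $\nu\le2\delta K$ and all $\nu'$ is $O(K^2\delta\log(1/\delta))$.

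At the other end, the condition $\nu'\ge(1-\delta)k$ confines $k$ to an interval of length $O(\delta K)$. By the second bound in \eqref{eq:bessel}, only $O(\min(\nu'-\nu,\delta K))$ integers are then relevant. The pair is counted for a set of $k$ of measure $O(\min(1,\delta K/(\nu'-\nu)))$, and the sum is again $O(K^2\delta\log(1/\delta))$.

Thus the pairs with an angular momentum outside $J=[\delta,1-\delta]$ contribute $O(\delta\log(1/\delta))$ to the mean of $R_2$. The number of points for $J$ differs from the full number by a factor $1+O(\delta)$. So the contribution of the other pairs lies, up to such a factor, between the pair correlations for $J$ of two fixed intervals of length $|I|+O(\delta)$. By the first part of the theorem, the upper limit of the left side of \eqref{eq:pair} is $O(\delta\log(1/\delta))$. Letting $\delta\to0$ completes the proof. \qed

\end{document}
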